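\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Question}[Theorem]{Question}
\newtheorem{lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[Theorem]{Remark}
\newtheorem*{Remark}{Remark}
\newtheorem*{Notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\p}{\partial_{\infty}}
\newcommand{\wY}{\widetilde Y}

\begin{document}

\title{Closed manifolds with infinitely many CAT(0) boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Croke and Kleiner showed that changing a locally $\CAT(0)$ metric on a $2$-complex can change the visual boundary of its universal cover. We show that this also happens for closed manifolds. In every dimension $n\geq 5$ we construct a closed topological manifold with infinitely many locally $\CAT(0)$ metrics whose universal covers have pairwise non-homeomorphic boundaries. No such manifold exists in lower dimensions.

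\medskip
\noindent
\textbf{AMS classification numbers}. Primary: 20F65. Secondary: 57N16, 53C23, 57P05.
\end{abstract}

\section{Introduction}

The universal cover of a closed nonpositively curved Riemannian $n$-manifold has visual boundary $S^{n-1}$, whatever the metric. Gromov~\cite{gromov} asked whether the boundary of a general cocompact $\CAT(0)$ space is likewise determined by the group. Croke and Kleiner~\cite{ck} showed that it is not, and Wilson~\cite{wilson} showed that their group has uncountably many boundaries; see also \cite{mooney,bzk,ss}. None of these examples is the fundamental group of a closed aspherical manifold.

For closed manifolds, the earlier results point toward uniqueness. The boundary is always a homology manifold with the homology of a sphere~\cite{bestvina}. It is a sphere if the metric is piecewise Euclidean on a PL triangulation~\cite{dj}. It is also a sphere if the dimension is at most four, by \cite{bestvina} and the work of Lytchak, Nagano, and Stadler~\cite{lns}. On a closed graph manifold the action on the boundary varies with the metric~\cite{ck02}, but the boundary remains $S^2$. Davis and Januszkiewicz~\cite{dj} constructed negatively curved manifolds whose boundaries are not spheres; these groups are hyperbolic, so their boundaries are again unique.

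To our knowledge, Gromov's question has remained open for closed manifolds. We answer it in every dimension not covered by the results above.

\begin{Theorem}\label{t:main}
For every $n\geq 5$, there is a closed topological $n$-manifold $M$ with infinitely many piecewise Euclidean locally $\CAT(0)$ metrics whose universal covers have pairwise non-homeomorphic visual boundaries.
\end{Theorem}

We distinguish the boundaries with the following invariant of a compact metrizable space $Z$. A two-point subset $F\subset Z$ is \emph{essential} if $Z-F$ has a nontrivial finite covering space. A \emph{limit pair} is an accumulation point in $Z\times Z$ of the set of ordered essential pairs. The \emph{chain number} $c(Z)$ is the least $m$ for which there are points $z_0,\dots,z_m$ such that $\{z_0,z_m\}$ is essential and every $(z_{j-1},z_j)$ is a limit pair. If there is no such $m$, then $c(Z)=\infty$.

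\begin{Theorem}\label{t:chain}
For every $n\geq5$, there is a closed topological $n$-manifold $M$ with piecewise Euclidean locally $\CAT(0)$ metrics $d_\theta$, for $\theta\in[0,\pi/2)$, so that the corresponding boundaries $Z_\theta$ satisfy
\[
c(Z_0)=\infty \qquad\text{and}\qquad c(Z_{\pi/2m})=m \quad\text{for all odd } m\geq 3 .
\]
\end{Theorem}

The deformation comes from a paper of Schreve and Stark~\cite{ss}, which builds on \cite{ck}. They skew the product of a surface and a circle by a homomorphism to $\rr$. Without skewing, the two endpoints of a distant lift of a boundary curve of the surface are close together on the equator of a suspension. After skewing, they lie at opposite nonzero latitudes and stay apart. Schreve and Stark detect this through local path components, which is not possible when the boundary is locally connected. We instead make each such lift parallel to a line whose link is a homology sphere that is not simply connected. Its endpoints then form an essential pair, and the topology of the boundary remembers them. The use of such a line to obtain an essential pair is due to Davis and Januszkiewicz~\cite[Section 5c]{dj}. Most of our work goes into proving that there are no other essential pairs.

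Our examples suggest two questions that we leave open.

\begin{Question}\label{q:1}
Can a closed manifold have two locally $\CAT(0)$ metrics, exactly one of which gives a sphere as boundary?
\end{Question}

\begin{Question}\label{q:2}
Do the spaces $Z_\theta$ represent uncountably many homeomorphism types?
\end{Question}

Concerning Question~\ref{q:1}, each $Z_\theta$ has essential pairs and so is not a sphere. Each is, however, a homology manifold, and in particular is locally connected. Ruane asked whether local connectivity forces the boundary of a one-ended $\CAT(0)$ group to be unique~\cite{kapovich}; see also the end of \cite{bzk}. Theorem~\ref{t:main} shows that even Poincar\'e duality does not.

In Section~\ref{s:example} we build the manifold and its metrics and describe the universal cover. In Section~\ref{s:essential} we determine the essential pairs; the answer is the same for all $\theta$. In Section~\ref{s:short} we bound the angle between the points of a limit pair, which bounds the chain number from below. In Section~\ref{s:chains} we construct chains of limit pairs and prove the two theorems. We use \cite{bh} for standard facts about $\CAT(0)$ spaces.

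\section{Main example}\label{s:example}

Let $L$ be a finite flag complex with vertex set $V$. Let $P_L\subset[-1,1]^V$ be the union of the faces parallel to $[-1,1]^\sigma$, where $\sigma$ ranges over the simplices of $L$; see \cite{davis}. Every vertex of $P_L$ has link $L$, so $P_L$ is locally $\CAT(0)$. Each edge has a \emph{type} in $V$, and at each vertex there is one edge of each type. If $K\subset L$ is a full subcomplex, then setting the other coordinates equal to $\pm1$ gives pairwise disjoint, locally convex copies of $P_K$.

Suppose $L$ is a flag PL triangulation of a closed connected $d$-manifold and $v$ is a vertex with link $O$. We call $(L,v)$ \emph{admissible} if:
\begin{itemize}
\item $O$ is the boundary of the $d$-dimensional cross-polytope;
\item some vertex lies outside the star of $v$;
\item for every such vertex, its neighbors in $O$ are pairwise adjacent.
\end{itemize}
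For example, a pentagon with any of its vertices is admissible.

\begin{lemma}\label{l:triangulation}
Every closed connected PL manifold of dimension $d\geq 2$ has an admissible triangulation.
\end{lemma}

\begin{proof}
Take any PL triangulation, and form its connected sum with the $d$-sphere $\{v,v'\}*O$ along a top simplex containing $v'$. The link of $v$ is still $O$. Let $K$ be the complement of the open star of $v$. Then $O$ is a full subcomplex of $K$.

Subdivide $K$ barycentrically relative to $O$. The new simplices have the form $\sigma\cup\{\hat\tau_1,\dots,\hat\tau_k\}$, where $\sigma$ is a possibly empty simplex of $O$, the $\tau_j$ are simplices of $K$ not in $O$, and $\sigma\subset\tau_1\subset\dots\subset\tau_k$. This complex is flag because $O$ is flag and full. The neighbors of $\hat\tau$ in $O$ are vertices of $\tau$, so they are pairwise adjacent. Restoring the cone $v*O$ gives the required triangulation.
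\end{proof}

Given an admissible pair, let $Y=P_L\cap\{x_v\geq0\}$. This is a connected locally $\CAT(0)$ space, and it is a $(d+1)$-manifold with boundary away from the vertices of $P_L$. Its boundary $\partial Y=P_L\cap\{x_v=0\}$ consists of at least two copies of $P_O$, each with a product collar of width one. The space $P_O$ is a flat torus, the product of $d$ circles of length $8$.

Choose two opposite vertices of $O$. Projection to the corresponding two coordinates sends $Y$ to the boundary of a square, and so defines a map
\[
s\colon Y\to\rr/8\zz .
\]
This map is affine on cubes. On each component of $\partial Y$ it is the projection to a circle factor.

\begin{Notation}
Fix $n\geq5$ and a PL homology $(n-2)$-sphere $\Lambda$ with a connected finite cover of degree greater than one. For $n=5$ we can take the Poincar\'e sphere. For $n>5$ we can take $\partial(\Lambda_0\times D^{n-4})$, where $\Lambda_0$ is the Poincar\'e sphere minus an open ball. Let $(L_1,v_1)$ be an admissible triangulation of $\Lambda$, and let $(L_2,v_2)$ be a pentagon with a chosen vertex. Let $Y_i$ and $s_i$ be the associated spaces and maps. Thus $Y_2$ is a surface with boundary. Set
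\[
M=(Y_1\times\partial Y_2)\ \cup_{\partial Y_1\times\partial Y_2}\ (\partial Y_1\times Y_2).
\]
\end{Notation}

\begin{lemma}\label{l:manifold}
The space $M$ is a closed connected topological $n$-manifold.
\end{lemma}

\begin{proof}
Clearly $M$ is compact and connected, and it is a manifold away from the points $(y,y')$ with $y$ a vertex of $P_{L_1}$. Near such a point $M$ is the product of $\rr$ and the open cone on $\Lambda$. This is an open subset of the double suspension of $\Lambda$, and the double suspension of a homology sphere is a sphere by the theorem of Cannon and Edwards~\cite{cannon}.
\end{proof}

We now skew both halves of $M$, as in \cite[Section 2]{ss}. We also write $s_i$ for a lift $\wY_i\to\rr$. Each component of $\partial Y_1\times\partial Y_2$ is a torus with coordinates $(z,s_1,s_2)$, where $z$ lies in a flat $(n-3)$-torus.

\begin{Theorem}\label{t:metrics}
For each $\theta\in[0,\pi/2)$ there is a piecewise Euclidean locally $\CAT(0)$ metric $d_\theta$ on $M$ in which the $s_1$- and $s_2$-directions of these tori meet at angle $\pi/2-\theta$.
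\end{Theorem}

\begin{proof}
The universal cover of a component of $Y_1\times\partial Y_2$ has coordinates $(y,s_2)\in\wY_1\times\rr$. The universal cover of a component of $\partial Y_1\times Y_2$ has coordinates $(y,z,s_1)\in\wY_2\times\rr^{n-3}\times\rr$. Pull back the product metrics by the homeomorphisms
\[
(y,s_2)\mapsto\Big(y,\ \frac{s_2+s_1(y)\sin\theta}{\cos\theta}\Big),\qquad
(y,z,s_1)\mapsto\Big(y,\ z,\ \frac{s_1+s_2(y)\sin\theta}{\cos\theta}\Big).
\]
A deck transformation changes $s_i(y)$ by a constant. Hence, in the new coordinates, it acts by a deck transformation on $\wY_i$ and a translation on the Euclidean factor. So both metrics descend. They are locally $\CAT(0)$, and they are piecewise Euclidean because $s_i$ is affine on cubes. On $\partial Y_1\times\partial Y_2$ both restrict to
\[
dz^2+\frac{ds_1^2+2\sin\theta\,ds_1\,ds_2+ds_2^2}{\cos^2\theta}.
\]
Both pieces have flat product collars, so the glued metric is flat near these tori.
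\end{proof}

\begin{Remark}
The metric $d_0$ is the \emph{right-angled} one. With this metric, $M$ is a higher-dimensional version of the flip graph manifolds of Kapovich and Leeb~\cite{kl}.
\end{Remark}

\subsection{Structure of the universal cover of $M$}

Fix $\theta$, let $X$ be the universal cover of $(M,d_\theta)$, and let $Z=Z_\theta=\p X$. A \emph{singular block} is a component of the preimage of $Y_1\times\partial Y_2$. It is isometric to $\wY_1\times\rr$, and the two ends of the $\rr$-factor are its \emph{poles}. A \emph{regular block} is a component of the preimage of $\partial Y_1\times Y_2$. It is isometric to $\wY_2\times\rr^{n-2}$. From now on we use these isometric product coordinates. A \emph{wall} is a component of the preimage of $\partial Y_1\times\partial Y_2$. Each wall $W$ is an $(n-1)$-flat lying in one block of each kind, so $\p W\cong S^{n-2}$. Blocks are convex and form a locally finite family. The graph with a vertex for each block and an edge for each wall is a tree.

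A wall $W$ cuts $X$ into two closed convex \emph{half-spaces} $D$ and $D'$, with
\[
\p D\cup\p D'=Z \qquad\text{and}\qquad \p D\cap\p D'=\p W .
\]
In particular, $\p D-\p W$ is open, and a path in $Z$ that starts in $\p D$ stays there until it first meets $\p W$. A \emph{branch} at a block $B$ is a half-space that is bounded by a wall of $B$ and does not contain $B$. If $\mathcal D$ is a set of branches at $B$, then $B\cup\bigcup_{D\in\mathcal D}D$ is closed and convex, and its boundary is $\p B\cup\bigcup_{D\in\mathcal D}\p D$. The boundaries of two distinct branches at $B$ meet only inside $\p B$.

Let $Y$ be $Y_1$ or $Y_2$. We call a component of the preimage of $\partial Y$ in $\wY$ a \emph{peripheral flat}. The next lemma is similar to the bridge estimates for strongly separated hyperplanes in \cite{bc}.

\begin{lemma}\label{l:bridge}
There is a constant $C$ with the following property. For any two distinct peripheral flats $A,A'\subset\wY$, there is a point $q\in A$ such that every geodesic from $A$ to $A'$ passes within distance $C$ of $q$.
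\end{lemma}

\begin{proof}
Let $L-v$ be the full subcomplex on the vertices other than $v$, and let $K$ be the universal cover of $P_{L-v}$. The space $\wY$ is obtained from $K$ by attaching collars along pairwise disjoint convex subcomplexes, namely the lifts of the copies of $P_O$. Let $A_0$ and $A_0'$ be the subcomplexes corresponding to $A$ and $A'$. Every geodesic from $A$ to $A'$ contains a geodesic of $K$ from $A_0$ to $A_0'$.

Let $e$ be an edge of $K$ that meets $A_0$ and is not contained in it. Removing the open carrier of its dual hyperplane leaves two convex subcomplexes. One of them, $K_e^-$, contains $A_0$. Let $K_e^+$ be the union of the other with the closed carrier; it is also convex. The type $u$ of $e$ lies outside the star of $v$, and every edge of $K_e^+\cap A_0$ has type in $O$ and adjacent to $u$. By admissibility these types span a simplex. Therefore the connected subcomplex $K_e^+\cap A_0$ lies in one cube and has diameter at most $2\sqrt d$.

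Let $e_0$ be the first edge of a shortest edge path from $A_0$ to $A_0'$. Its hyperplane separates these subcomplexes, so $A_0'\subset K_{e_0}^+$. Now take any geodesic from $A_0$ to $A_0'$, and let $y$ be its last point in $A_0$. Just after $y$, the geodesic lies in the interior of a cube not contained in $A_0$. Choose an edge $e$ of this cube that meets $A_0$ and is not contained in it. Then $y\in K_e^+$. The geodesic leaves the convex set $K_e^-$, so it ends in $K_e^+$.

Thus the convex subcomplexes $A_0$, $K_e^+$, and $K_{e_0}^+$ meet pairwise. By the Helly property they have a common point. So $y$ is within $4\sqrt d$ of every point of $K_{e_0}^+\cap A_0$. Take $q\in A$ at distance one from this set, and let $C=4\sqrt n+1$.
\end{proof}

\begin{lemma}\label{l:flats}
Let $A\subset\wY$ be a peripheral flat. Let $\tau\in\pi_1(Y)$ translate $A$ in the $s$-direction, and let $\omega^\pm\in\p A$ be the ends of an axis of $\tau$.
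\begin{enumerate}[\upshape(1)]
\item If $A'\neq A$ is a peripheral flat, then $\p A\cap\p A'=\emptyset$.
\item If $A'\neq A$ and $\omega\in\p A'$, then $\tau^{\pm k}\omega\to\omega^\pm$ as $k\to\infty$.
\item There is $g\in\pi_1(Y)$ with $gA\neq A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q$ be given by Lemma~\ref{l:bridge}. Asymptotic rays in $A$ and $A'$ would give geodesics from $A$ to $A'$ that have bounded length and are arbitrarily far from $q$. This proves (1).

A ray from a point of $A$ to $\omega$ is a limit of geodesics from $A$ to $A'$, so it passes within $C$ of $q$. Apply this to the ray from $\tau^{\mp k}q$. We find that the ray from $q$ to $\tau^{\pm k}\omega$ passes within $C$ of $\tau^{\pm k}q$, which proves (2).

If $A$ were invariant under $\pi_1(Y)$, then $\p A=\p\wY$. Since $\partial Y$ is disconnected, this contradicts (1).
\end{proof}

An \emph{end} of the tree of blocks is represented by a sequence of half-spaces $D_1\supset D_2\supset\cdots$ whose walls $W_1,W_2,\dots$ are consecutive edges of a ray. Its \emph{limit set} is the compact set $\Phi=\bigcap_k\p D_k$.

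We will use two standard facts about a compact subset of a metrizable space. A finite covering of the subset extends to a neighborhood. Also, if a finite covering of a neighborhood is trivial over the subset, then it is trivial over a smaller neighborhood.

\begin{lemma}\label{l:ends}
Distinct ends have disjoint limit sets. The limit set $\Phi$ of an end has dimension at most one, and every finite covering of $\Phi$ is trivial.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:flats}(1), the boundaries of two walls of a block meet only in the boundary of its Euclidean factor. A pole of a singular block is not in the boundary of the Euclidean factor of an adjacent regular block. Hence no point of $Z$ lies in the boundaries of three consecutive walls. A point in the limit sets of two ends would lie in $\p W$ for every wall $W$ between them. This proves the first claim.

The compact contractible sets $D_k\cup\p D_k$ are nested and have intersection $\Phi$. A finite covering of $\Phi$ therefore extends to one of them, and so it is trivial.

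To bound the dimension, fix $p\notin D_1$. A ray from $p$ to a point of $\Phi$ crosses every $W_k$, since otherwise its endpoint would lie in the boundaries of $W_k$, $W_{k+1}$, and $W_{k+2}$. Consider the infinitely many $k$ for which $W_k$ and $W_{k+1}$ lie in a singular block. By Lemma~\ref{l:bridge}, there is a line $\ell_k=\{q\}\times\rr\subset W_k$ that all these rays pass within distance $C$. Also, $d(p,\ell_k)\to\infty$.

For large $k$ and $\xi\in\Phi$, let $x_k(\xi)$ be the first point of the ray $p\xi$ at distance $C+1$ from $\ell_k$. The distance to $\ell_k$ is convex along the ray and later takes a value at most $C$. Hence it is strictly decreasing at $x_k(\xi)$, and $x_k$ is continuous. Let $f_k\colon\Phi\to\ell_k$ be $x_k$ followed by nearest point projection. If $f_k(\xi)=f_k(\xi')$, then the two rays come within $2C+2$ of each other at distance at least $d(p,\ell_k)-C-1$ from $p$. So the fibers of $f_k$ have diameter tending uniformly to zero. A compact metric space that has maps to $\rr$ with arbitrarily small fibers has dimension at most one.
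\end{proof}

\section{Essential pairs in the boundary}\label{s:essential}

In this section we show that the topology of $Z$ determines the poles of the singular blocks.

\begin{Theorem}\label{t:essential}
For every $\theta$, a two-point subset of $Z$ is essential if and only if it is the pair of poles of a singular block.
\end{Theorem}

\subsection{Pairs of poles}

\begin{lemma}\label{l:poles}
The poles of a singular block form an essential pair.
\end{lemma}

\begin{proof}
Let $F$ be the pair of poles of $B=\wY_1\times\rr$, and let $y\in\wY_1$ be a vertex. A ray from $(y,0)$ that starts along $\{y\}\times\rr$ stays in this line. So for $\xi\in Z-F$, an initial segment of the ray from $(y,0)$ to $\xi$ projects to a nonconstant geodesic in $\wY_1$. Its direction at $y$ defines a continuous map $f\colon Z-F\to L_1$. Let $\widehat L\to L_1$ be a connected finite cover of degree greater than one. We show that its pullback by $f$ is nontrivial.

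The link of $v_1$ is connected, so some edge loop in $L_1-v_1$ has nontrivial monodromy. Let $\gamma$ be a shortest such loop. It has no repeated vertex and no chord, since either would express it as a product of two shorter loops. It has length at least four, since $L_1$ is flag. So $\gamma$ is a full subcomplex of $L_1$.

The copy of $P_\gamma$ through the image of $y$ is a closed locally convex surface in $Y_1$. It lifts to a convex topological plane $\Pi\subset\wY_1$ in which $y$ has link $\gamma$. Identify $\Pi$ with $\Pi\times\{0\}$. The visual compactification of the piecewise Euclidean $\CAT(0)$ surface $\Pi$ is a closed disc with boundary $\p\Pi$; see \cite[Section 3b]{dj}. Hence $f$ restricts to a homotopy equivalence from the circle $\p\Pi\subset Z-F$ to $\gamma$. The pullback is nontrivial over this circle.
\end{proof}

\subsection{All other pairs}

We need the following theorem of Bestvina~\cite{bestvina}: the visual boundary of the universal cover of a closed $n$-manifold with a piecewise Euclidean locally $\CAT(0)$ metric is a homology $(n-1)$-manifold over $\zz/2$. A compact metrizable finite-dimensional homology manifold is a cohomology manifold~\cite[Section V.16]{bredon}. Thus $Z$ is locally connected, and hence locally path connected. Moreover, for every open $U\subset Z$, the group $H_c^{n-1}(U;\zz/2)$ has one $\zz/2$ summand for each component of $U$.

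Call a closed subset $T\subset Z$ \emph{thin} if $\dim T\leq1$. For thin $T$, the exact sequence for cohomology with compact supports gives
\[
H^{n-1}_c(U-T;\zz/2)\cong H_c^{n-1}(U;\zz/2).
\]
So if $U$ is nonempty, open, and connected, then $U-T$ is nonempty and path connected. The same holds for open subsets of each sphere $\p W$, since $n-2\geq3$.

For the rest of the section, $F\subset Z$ is a two-point set that is not the pair of poles of a singular block, and $E\to Z-F$ is a finite covering. We prove that $E$ is trivial by constructing sections one block at a time.

\begin{lemma}\label{l:thin}
Let $D$ be a half-space or all of $X$, and let $T\supset F$ be thin. If $E$ is trivial over $\p D-T$, then it is trivial over $\p D-F$.
\end{lemma}

\begin{proof}
Let $z\in\p D-F$, and let $U\subset Z-F$ be an evenly covered open neighborhood of $z$. We claim there is an open neighborhood $U'\subset U$ of $z$ such that $(U'\cap\p D)-T$ is nonempty and lies in one path component of $(U\cap\p D)-T$.

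If $z$ is interior to $\p D$, take $U'$ connected and contained in $\p D$. Otherwise $z\in\p W$, where $W$ is the wall of $D$. Choose an open ball $\beta$ of $\p W$ with $z\in\beta\subset U$, and choose $U'$ connected with $U'\cap\p W\subset\beta$. Any point of $(U'\cap\p D)-T$ can be joined in $U'-T$ to a point of $\p W$. Until it first meets $\p W$, the path stays in $\p D$. So the point is joined in $(U\cap \p D)-T$ to the path connected set $\beta-T$. This proves the claim.

It follows that $\p D-T$ is dense in $\p D-F$, and that any section over $\p D-T$ sends $(U'\cap\p D)-T$ into one sheet over $U$. Therefore each section extends continuously to $\p D-F$, and disjoint sections have disjoint extensions.
\end{proof}

We say a half-space $D$ is \emph{good} if $E$ is trivial over $\p D-F$.

\begin{lemma}\label{l:block}
For each block $B$ there is a thin set $T_B\subset\p B$ with the following property. If $\mathcal D$ is a set of good branches at $B$, and $T\supset F\cup T_B$ is thin, then $E$ is trivial over
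\[
\Big(\p B\cup\bigcup_{D\in\mathcal D}\p D\Big)-T .
\]
\end{lemma}

\begin{proof}
Write $B$ as a product $B'\times\rr$ so that one end $\sigma$ of the $\rr$-factor is not in $F$. For a singular block this is possible by the assumption on $F$. For a regular block there are infinitely many Euclidean directions to choose from. Then $\p B$ is the suspension of $\p B'$, with suspension points $\sigma$ and $\nu$. Let $T_B$ be the union of $\nu$ and the suspension arcs from the points of $F\cap\p B$ to $\nu$. The set $\p B-T_B$ contracts to $\sigma$ along suspension arcs, so $E$ is trivial over it.

Let $\varphi$ be a section from a trivialization over $\p B-T$. For $D\in\mathcal D$ with wall $W$, the set $\p W-T$ is nonempty and connected. So exactly one section from a trivialization over $\p D-T$ agrees with $\varphi$ on $\p W-T$. Use it to extend $\varphi$ over $\p D-T$. This gives a well-defined section, which is continuous on $\p B-T$ and on each $\p D-T$. It remains to check continuity of the whole section at a point $z\in\p B-T$.

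Choose a connected, evenly covered open neighborhood $U\subset Z-T$ of $z$ such that $\varphi(U\cap\p B)$ lies in one sheet. Let $z'\in U\cap\p D$ for some $D\in\mathcal D$, and join $z'$ to $z$ by a path in $U$. The path stays in $\p D$ until it first meets $\p W\subset\p B$. So $\varphi(z')$ lies in the same sheet, and $\varphi$ is continuous at $z$. Repeating this for each section of the trivialization over $\p B-T$ trivializes $E$.
\end{proof}

Call an end of the tree \emph{exceptional} if its limit set meets $F$. By Lemma~\ref{l:ends}, there are at most two exceptional ends.

\begin{lemma}\label{l:good}
A half-space that contains no exceptional end is good.
\end{lemma}

\begin{proof}
Suppose such a half-space $D_1$ is not good. It is the union of one block $B$ and all but one of the branches at $B$. By Lemmas~\ref{l:block} and~\ref{l:thin}, one of these branches, $D_2\subset D_1$, is not good. Continuing, we obtain half-spaces $D_1\supset D_2\supset\cdots$, none of them good, which define an end in $D_1$.

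The limit set $\Phi$ of this end misses $F$. By Lemma~\ref{l:ends}, $E$ is trivial over $\Phi$, and hence over a neighborhood of $\Phi$. That neighborhood contains $\p D_k$ for large $k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:essential}]
By Lemma~\ref{l:poles}, it suffices to show that $E$ is trivial. Fix a block $B_0$. Let $\mathcal S$ be the subtree formed by $B_0$ and the rays from $B_0$ to the exceptional ends. Let $\Phi$ be the union of the limit sets of these ends; it may be empty. For $B\in\mathcal S$, let $Z_B$ be the union of $\p B$ and the boundaries of the branches at $B$ that contain no block of $\mathcal S$. These branches are good by Lemma~\ref{l:good}.

The closed sets $Z_B$ give a locally finite cover of $Z-\Phi$. Indeed, cut $\mathcal S$ far out along each of its rays. Then $Z$ is the union of finitely many $Z_B$ and the boundaries of the half-spaces beyond the cuts. These boundaries contain all the other $Z_B$, and they decrease to $\Phi$ as the cuts recede. Consequently
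\[
T=F\cup\Phi\cup\bigcup_{B\in\mathcal S}T_B
\]
is closed. It is thin by Lemma~\ref{l:ends} and the countable closed sum theorem for dimension. By Lemma~\ref{l:block}, $E$ is trivial over each $Z_B-T$.

If $B,B'\in\mathcal S$ share a wall $W$, then $Z_B\cap Z_{B'}=\p W$, and $\p W-T$ is nonempty and connected. Starting at $B_0$, we can therefore choose trivializations that agree for adjacent blocks of $\mathcal S$. They then agree on every overlap, since $Z_B\cap Z_{B'}\subset\p W$ for each wall $W$ between $B$ and $B'$. By local finiteness they combine to a trivialization over $Z-T$. Lemma~\ref{l:thin} shows that $E$ is trivial over $Z-F$.
\end{proof}

\section{Limit pairs are short}\label{s:short}

Let $\angle$ denote the angular metric on $Z$. It is lower semicontinuous with respect to the cone topology~\cite[Proposition II.9.5]{bh}.

\begin{Theorem}\label{t:short}
Every limit pair $(x,y)$ in $Z_\theta$ satisfies $\angle(x,y)\leq2\theta$. Consequently, $c(Z_0)=\infty$, and $c(Z_\theta)\geq\pi/(2\theta)$ for $\theta>0$.
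\end{Theorem}

\begin{proof}
By Theorem~\ref{t:essential}, there are distinct singular blocks $B_k$ whose poles $e_k^+$ and $e_k^-$ converge to $x$ and $y$. Fix a point $p$ in the interior of a singular block, which we may assume is different from every $B_k$. The path in the tree from this block to $B_k$ passes through a last regular block $\wY_2\times\rr^{n-2}$. It enters through a wall $A_k'\times\rr^{n-2}$ and leaves through a different wall $A_k\times\rr^{n-2}\subset B_k$.

Let $h_k^\pm$ be the ends of the horizontal line $A_k\times\{0\}$. The poles $e_k^\pm$ are the ends of an $s_2$-line in the wall. By the formula in the proof of Theorem~\ref{t:metrics}, such a line has slope $\tan\theta$ over $A_k$. So we can choose signs with
\begin{equation}\label{e:angle}
\angle(e_k^+,h_k^+)=\angle(e_k^-,h_k^-)=\theta .
\end{equation}

We show that $h_k^+$ and $h_k^-$ approach each other. Apply Lemma~\ref{l:bridge} to $A_k$ and $A_k'$ to obtain $q\in A_k$, and let $Q=\{q\}\times\rr^{n-2}$. Let $b_k=(q,u_0)$ be the point of $Q$ nearest to $p$, and let $R_k=d(p,b_k)$. Since $Q\subset B_k$, we have $R_k\to\infty$.

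For $a\in A_k$, the geodesic from $p$ to $(a,u_0)$ has length at most $R_k+d(q,a)$. It crosses $A_k'\times\rr^{n-2}$, so it contains a point $w=(q',u)$ with $d(q',q)\leq C$. Its length after $w$ is at least $d(q,a)-C$. Hence $d(p,w)\leq R_k+C$, and the point $w'=(q,u)\in Q$ satisfies $d(p,w')\leq R_k+2C$. Since $Q$ is convex,
\[
d(b_k,w')^2\leq d(p,w')^2-R_k^2\leq4CR_k+4C^2 .
\]
So the geodesic passes within $C+2\sqrt{CR_k+C^2}$ of $b_k$. Letting $a$ tend to either end of $A_k$, the same holds for the rays from $p$ to $h_k^+$ and $h_k^-$. This distance is $o(R_k)$. By convexity of the metric, after passing to a subsequence, $h_k^+$ and $h_k^-$ converge to the same point $h\in Z$.

Now \eqref{e:angle} and lower semicontinuity give $\angle(x,h)\leq\theta$ and $\angle(y,h)\leq\theta$. Thus $\angle(x,y)\leq2\theta$. The two points of an essential pair are the ends of a geodesic line and have angle $\pi$, so the bounds on $c$ follow from the triangle inequality.
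\end{proof}

\section{Chains of limit pairs}\label{s:chains}

We finish by showing that the bound in Theorem~\ref{t:short} is attained.

\begin{Theorem}\label{t:upper}
If $m\geq3$ is odd and $\theta=\pi/(2m)$, then $c(Z_\theta)\leq m$.
\end{Theorem}

Fix a wall $W$ between a singular block $B_1$ and a regular block $B_2$. Let $S\subset\p W$ be the boundary of a plane in $W$ spanned by the $s_1$- and $s_2$-directions. This circle contains the poles $e^\pm$ of $B_1$ and the ends $f^\pm$ of the $s_1$-lines, and $\angle(e^+,f^+)=\pi/2-\theta$. Let $r_1$ be the reflection of $S$ fixing $e^\pm$, and let $r_2$ be the reflection fixing $f^\pm$. The idea of following points under these two reflections is close to Wilson's method in \cite{wilson}.

Each $B_i$ contains a convex subset $\wY_i\times\rr$, where the $\rr$-factor has ends $e^\pm$ for $i=1$ and $f^\pm$ for $i=2$. Its boundary is the suspension of $\p\wY_i$. Write $[\omega,t]_i$ for the point over $\omega\in\p\wY_i$ at latitude $t\in[-\pi/2,\pi/2]$. The group $\pi_1(Y_i)$ acts by deck transformations of $X$, and
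\[
g[\omega,t]_i=[g\omega,t]_i .
\]
Let $A_i\subset\wY_i$ be the peripheral flat corresponding to $W$. Let $\tau_i$, $\omega_i^\pm$, and $g_i$ be as in Lemma~\ref{l:flats}. Then $S$ is the union of the two semicircles $\{[\omega_i^+,t]_i\}$ and $\{[\omega_i^-,t]_i\}$, and $r_i$ interchanges them while preserving latitude. With the appropriate choice of signs,
\[
e^+=[\omega_2^+,\theta]_2 \qquad\text{and}\qquad e^-=[\omega_2^-,-\theta]_2 .
\]

\begin{lemma}\label{l:reflect}
\begin{enumerate}[\upshape(1)]
\item The pair $\big(e^+,\,[\omega_2^+,-\theta]_2\big)$ is a limit pair.
\item If $x,y\in S$ form a limit pair and lie in a closed semicircle bounded by the fixed points of $r_i$, then $(r_ix,r_iy)$ is a limit pair.
\end{enumerate}
\end{lemma}

\begin{proof}
The pairs $\tau_2^kg_2(e^+,e^-)$ are essential. By Lemma~\ref{l:flats}(2), both $\tau_2^kg_2\omega_2^+$ and $\tau_2^kg_2\omega_2^-$ converge to $\omega_2^+$. Hence these pairs converge to $\big([\omega_2^+,\theta]_2,[\omega_2^+,-\theta]_2\big)$. No term equals the limit, by Lemma~\ref{l:flats}(1). This proves (1).

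The set of limit pairs is closed and invariant under homeomorphisms of $Z$. If $x=[\omega_i^\pm,t]_i$ and $y=[\omega_i^\pm,t']_i$, with the same sign in both, then Lemma~\ref{l:flats}(2) gives $\tau_i^{\mp k}g_i(x,y)\to(r_ix,r_iy)$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:upper}]
Divide $S$ into $2m$ arcs of length $2\theta=\pi/m$, with a vertex at $e^+$. Then $e^-$ is a vertex. So are $f^\pm$, because
\[
\frac\pi2-\theta=\frac{m-1}{2}\cdot\frac{\pi}{m}
\]
and $m$ is odd. Hence $r_1$ and $r_2$ permute the arcs, and each arc lies in a closed semicircle bounded by the fixed points of $r_i$, for both $i$.

The rotation $r_1r_2$ moves each arc by $m-1$ places. Since $\gcd(m-1,2m)=2$, its powers include every rotation by an even number of places. The reflection $r_1$ interchanges two adjacent arcs. So $r_1$ and $r_2$ generate a group that is transitive on the arcs.

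By Lemma~\ref{l:reflect}(1), the endpoints of one arc form a limit pair. By Lemma~\ref{l:reflect}(2), the endpoints of every arc do. The $m$ arcs in a semicircle from $e^+$ to $e^-$ give the required chain.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:chain}]
Lemma~\ref{l:manifold} and Theorem~\ref{t:metrics} provide the manifold and the metrics. Theorems~\ref{t:short} and~\ref{t:upper} give $c(Z_0)=\infty$ and $c(Z_{\pi/2m})=m$ for odd $m\geq3$. The chain number is a topological invariant, so these boundaries are pairwise non-homeomorphic.
\end{proof}

\begin{remark}
The right-angled boundary differs from every skewed one. By Theorem~\ref{t:short}, all limit pairs of $Z_0$ lie on the diagonal; that is, its essential pairs have diameters tending to zero. By Lemma~\ref{l:reflect}(1), this fails in $Z_\theta$ for every $\theta>0$.
\end{remark}

\begin{remark}
For $n=5$, the manifold $M$ can be chosen to be smoothable. Take $\Lambda$ to be the Brieskorn sphere $\Sigma(2,5,7)$. Its fundamental group is nontrivial and residually finite, and it bounds a smooth contractible $4$-manifold~\cite{ak}. Replace a cone neighborhood of each vertex of $Y_1$ by this $4$-manifold. This produces a PL $5$-manifold, which is smoothable, together with a cell-like map onto $M$. A cell-like map between closed manifolds of the same dimension at least five is a limit of homeomorphisms~\cite{siebenmann}.
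\end{remark}

\end{document}
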